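\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Optimal jet determination for CR hypersurfaces]{The optimal order of jet determination for\\ finitely nondegenerate CR hypersurfaces}
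\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a local CR diffeomorphism of a real hypersurface in $\bC^N$ which is $k$-nondegenerate at a point is determined by its jet of order $\max\{2,k\}$ at that point. This order is optimal for every $k$ and replaces the bound $2k$ of Baouendi, Ebenfelt and Rothschild. More generally, an automorphism of an essentially finite hypersurface is determined by its $2$-jet and its restriction to one Segre variety. The proofs study the leading term of a symmetry. When the Freeman bundles have constant rank and the Levi form is semidefinite, we show that $2$-jets suffice for every $k$, using the action of this term on the core, the graded space of symmetric tensors into which Santi assembled the Levi forms of higher order. It follows that the optimal order at a general point of a holomorphically nondegenerate real-analytic hypersurface is $\max\{2,N-2\}$.
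\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M\subset\bC^N$, $N=n+1\geq 2$, be a smooth real hypersurface with defining function $\rho$, and let $L_1,\ldots,L_n$ be a local basis of its antiholomorphic tangent fields. If $\rho_x$ is the complex gradient of $\rho$, the Levi forms of all orders are measured by the integers
\begin{equation}\label{eq:ranks}
e_D(x_0)=\dim\operatorname{span}\{L^\alpha\rho_x(x_0)\mid |\alpha|\leq D\}\,,\qquad x_0\in M\,.
\end{equation}
The Levi form has rank $e_1-1$. One calls $M$ \emph{$k$-nondegenerate} at $x_0$ if $k$ is the least integer with $e_k(x_0)=N$, and \emph{finitely nondegenerate} if such a $k$ exists. We refer to \cite{BER} for background.

The jet determination problem asks how many derivatives at $x_0$ are needed to distinguish two local CR diffeomorphisms of $M$; see the survey \cite{LM2}. For $k=1$ the answer is two, by the work of Tanaka and of Chern and Moser \cite{Ta,CM}. For arbitrary $k$, Baouendi, Ebenfelt and Rothschild proved that $2k$-jets suffice in the real-analytic category \cite{BER1}, and Ebenfelt extended this to smooth hypersurfaces \cite{Eb}. In particular, jets of order $2N-2$ suffice at a general point of a holomorphically nondegenerate real-analytic hypersurface. The factor two arises as follows. One spends $k$ derivatives to recover the map on the Segre variety through $x_0$, and $k$ more to pass from this variety to an open set.

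Better bounds are known in special classes. Two derivatives suffice at points of finite type in $\bC^2$, by Ebenfelt, Lamel and Zaitsev \cite{ELZ}. Kol\'a\v{r}, Meylan and Zaitsev obtained determination by weighted $2$-jets when the multitype model is holomorphically nondegenerate \cite{KMZ}. Sykes and Zelenko obtained determination by weighted $3$-jets for $2$-nondegenerate structures with a one-dimensional Levi kernel and a constant symbol \cite{SZ}. On the other hand, no fixed order works for all hypersurfaces in $\bC^3$ \cite{KM}. To our knowledge, for $N\geq3$ and $k\geq2$ the general bound $2k$ has been neither lowered nor shown to be attained.

The {\bf main aim} of this paper is to find the optimal order. We prove that:
\begin{itemize}
\item[(i)] at any $k$-nondegenerate point, jets of order $\max\{2,k\}$ suffice (Theorem \ref{thm:main});
\item[(ii)] if moreover the ranks \eqref{eq:ranks} are locally constant and the Levi form is semidefinite, then $2$-jets suffice (Theorem \ref{thm:definite});
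\item[(iii)] at a general point of a connected holomorphically nondegenerate real-analytic hypersurface, jets of order $\max\{2,N-2\}$ suffice (Corollary \ref{cor:generic}).
\end{itemize}
The order in (i) is optimal for all $k\geq1$ and $N\geq3$, and that in (iii) for all $N\geq2$. Statement (i) rests on the fact that the second step of the classical argument costs nothing beyond the $2$-jet. We prove this for all \emph{essentially finite} hypersurfaces (Theorem \ref{thm:segre}). For this larger class, finite determination is due to \cite{BER2}, and a locally bounded order to Lamel and Mir \cite{LM1}.

The proof of (ii) relies on an idea of Santi \cite{San}, who used it to construct homogeneous models. He collects the Levi forms of all orders into one graded space of symmetric tensors, the \emph{core}, and places it, together with the symmetries, inside the graded contact algebra. We use the core as a test object: the leading term of a hypothetical symmetry has to act on it, and this is very restrictive because the core is finite-dimensional. The leading term is a contact Hamiltonian, and positivity makes it produce elements of the core of unbounded degree. For (i) we need no constancy of ranks, and the obstruction is that a certain eigenvalue must be constant.

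The paper is organized as follows. In \S\ref{sec:2} we fix normal coordinates, define the core at an arbitrary finitely nondegenerate point, and reduce the problem to vector fields. In \S\ref{sec:3} we prove Theorems \ref{thm:segre} and \ref{thm:main}. Section \ref{sec:4} treats hypersurfaces with constant ranks by means of the contact algebra. In \S\ref{sec:5} we give the examples which establish optimality and delimit the hypotheses. Appendix \ref{app} supplies the commutative algebra needed in the essentially finite case.

Some ingredients are borrowed. The first step of the proof of Theorem \ref{thm:segre} is the argument of \cite{BER1}. The passage to leading terms is in the tradition of \cite{CM,KMZ}, and the contact algebra was applied to symmetries of degenerate hypersurfaces by Kruglikov and Santi \cite{KS}. Lemma \ref{lem:core} is a coordinate form of properties of the core found in \cite{San}. We claim no novelty for the sharp examples.

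\medskip\noindent
{\it Notations.} For a power series $g$, we write $\bar g$ for the series with conjugated coefficients. The \emph{initial form} of $g\neq0$ is its homogeneous part of lowest degree. For a linear space $K$ of series, $\gr K$ is the span of the initial forms of its elements. A vector field has \emph{order} $m$ if the least order of its coefficients at the origin is $m$.

\section{Main definitions and preliminaries}\label{sec:2}

\subsection{Normal coordinates and the core}
There are formal coordinates $x=(z,w)\in\bC^n\times\bC$ centred at the base point, convergent if $M$ is real-analytic, in which $M$ is given by $w=Q(z,\bar z,\bar w)$ with
\begin{equation}\label{eq:normal}
Q(z,0,\tau)=Q(0,\chi,\tau)=\tau\,,\qquad Q\bigl(z,\chi,\bar Q(\chi,z,w)\bigr)=w\,;
\end{equation}
see \cite[Ch.~IV]{BER}. Here $y=(\chi,\tau)$ stands for the conjugate variables. The \emph{Segre variety} of the origin is $S=\{w=0\}$. A \emph{formal equivalence} is an invertible formal map $\Psi$, fixing the origin, such that $(\Psi,\bar\Psi)$ identifies the ideals $(w-Q)$ of the two hypersurfaces. Local biholomorphisms between real-analytic hypersurfaces, and Taylor series of smooth CR diffeomorphisms, are formal equivalences.

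We set
\begin{equation}\label{eq:R}
R(z,\chi)=Q(z,\chi,0)=\sum_\alpha R_\alpha(\chi)z^\alpha=\sum_{j=1}^n\chi_jh_j(z)+O(|\chi|^2)\,.
\end{equation}
The hypersurface is $k$-nondegenerate at $0$ exactly when $k$ is the least integer such that the differentials $dR_\alpha(0)$, $|\alpha|\leq k$, span $(\bC^n)^*$; see \cite[Ch.~XI]{BER}.

\begin{definition}
We call $M$ \emph{essentially finite} at $0$ if the $R_\alpha$ generate an ideal of finite codimension in $\bC[[\chi]]$. We denote by $\ell$ the least integer such that the matrix $(\partial R_\alpha/\partial\chi_j)$, $|\alpha|\leq\ell$, has rank $n$ over the field of fractions of $\bC[[\chi]]$.
\end{definition}

A $k$-nondegenerate hypersurface is essentially finite and has $\ell\leq k$. The integer $\ell$ is finite for every essentially finite hypersurface, as we recall in Appendix \ref{app}.

\begin{definition}
Let $M$ be $k$-nondegenerate at $0$ and let $H\subset\bC[[z]]$ be the span of $1,h_1,\ldots,h_n$. The \emph{core} of $M$ at $0$ is the graded space
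$$
\gh=\gr H=\gh^0\oplus\gh^1\oplus\cdots\oplus\gh^k\subset\bC[z]\,.
$$
\end{definition}

The coefficient of $z^\alpha$ in $h_j$ is $\partial_jR_\alpha(0)$. Hence $k$-nondegeneracy says that $\dim H=N$ and that $k$ is the top degree of $\gh$. When the ranks \eqref{eq:ranks} are constant, $\gh^D$ with $D\geq1$ is, up to conjugation, the holomorphic part of the component of degree $D-2$ of Santi's core, realized in a symmetric power as in \cite[\S3]{San}. This explains the name, but the identification is not used in the proofs.

\subsection{Infinitesimal automorphisms}
A formal vector field
$$
X=A(z,w)\partial_w+\sum_{i=1}^n B_i(z,w)\partial_{z_i}
$$
is an \emph{infinitesimal automorphism} if $X+\bar X$ preserves the ideal $(w-Q)$, where $\bar X$ acts in the variables $y$. This is the identity
\begin{equation}\label{eq:tangent}
A(z,Q)-\sum_iB_i(z,Q)\,Q_{z_i}=\bar A(\chi,\tau)\,Q_\tau+\sum_i\bar B_i(\chi,\tau)\,Q_{\chi_i}
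\end{equation}
in $\bC[[z,\chi,\tau]]$. We denote the common value of the two sides by $f$. Since $Q\equiv\tau$ modulo $(z)$, the left-hand side shows that
\begin{equation}\label{eq:order}
f\in(z,\tau)^m\qquad\text{if $X$ has order at least $m$.}
\end{equation}

\begin{lemma}\label{lem:log}
Let $\Psi\neq\id$ be a formal automorphism of $(M,0)$ such that $\Psi-\id$ has order $m\geq2$. Then $M$ has an infinitesimal automorphism $X$ of order $m$. If $\Psi$ is the identity on $S$, then $X$ can be chosen divisible by $w$.
\end{lemma}

\begin{proof}
The operator $\Psi^*-1$ raises orders on $\bC[[x]]$. Therefore
$$
X=\log\Psi^*=\sum_{i\geq1}\frac{(-1)^{i+1}}{i}(\Psi^*-1)^i
$$
converges formally. It is a derivation with the same initial form as $\Psi-\id$. The logarithm of $(\Psi,\bar\Psi)^*$ is $X+\bar X$, and each term of its series preserves the closed ideal $(w-Q)$. If $\Psi$ is the identity on $S$, the image of $\Psi^*-1$ lies in $(w)$, and so does that of $X$.
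\end{proof}

\section{Automorphisms fixing the Segre variety}\label{sec:3}

We begin with a statement of linear algebra.

\begin{lemma}\label{lem:eigen}
Let $U$ and $V$ be finite-dimensional complex subspaces of a field $\kappa\supset\bC$, and let $T:U\to\kappa$ be $\bC$-linear. Suppose that $h\in U[[z]]$ is nonzero and that $\lambda\in V[[z]]$ satisfies $Th=\lambda h$, where $T$ acts on coefficients. Then $\lambda$ does not depend on $z$.
\end{lemma}

\begin{proof}
We may assume $V\neq0$. Let $Z$ be the finite-dimensional span of $TU$ and $VU$, and set
$$
E=\{\mu\in V\mid T-\mu:U\to Z\text{ is not injective}\}\,.
$$
This is the zero set of the maximal minors of $T-\mu$, which are polynomials in $\mu$. Choose norms on $U$, $V$ and $Z$. Since $\kappa$ has no zero divisors, compactness of the unit spheres gives $c>0$ with $|\mu u|\geq c|\mu||u|$. Thus $|\mu|\leq\|T\|/c$ on $E$. A bounded complex algebraic set is finite, so $E$ is finite.

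By the Nullstellensatz, for each linear coordinate $\mu_i$ on $V$ the ideal of the minors contains a nonzero polynomial in $\mu_i$ alone. Over the field of fractions of $\bC[[z]]$, the map $T-\lambda$ has $h$ in its kernel, so all the minors vanish at $\lambda$. Each coordinate of $\lambda$ is therefore algebraic over $\bC$, hence constant.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $M$ be essentially finite at $0$ and let $\eta$ be a formal vector field in the variables $\chi$. If
$$
\eta R=\Lambda R\qquad\text{with}\qquad\Lambda\in\bC[[z,\chi]]\,,\quad\Lambda(0,\chi)=0\,,
$$
then $\eta=0$.
\end{proposition}

\begin{proof}
We treat here the finitely nondegenerate case, which is all that Theorem \ref{thm:main} requires. The general case is proved in Appendix \ref{app}.

Suppose that $\eta\neq0$, and let $T$ be its initial form, with coefficients of degree $d$. The part of $R$ of lowest degree in $\chi$ is $h=\sum_j\chi_jh_j(z)$. The $h_j$ are linearly independent, so
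$$
Th=\sum_j(T\chi_j)\,h_j(z)\neq0\,.
$$
Consequently the part $\lambda$ of $\Lambda$ of lowest degree in $\chi$ has degree $d-1$, and $Th=\lambda h$. Apply Lemma \ref{lem:eigen} with $\kappa=\bC(\chi)$, with $U$ the linear forms, and with $V$ the forms of degree $d-1$. We find that $\lambda$ does not depend on $z$. Since it vanishes at $z=0$, it is zero. This contradicts $Th\neq0$.
\end{proof}

\begin{theorem}\label{thm:segre}
Let $M$ be essentially finite at $0$ and let $\Psi_1,\Psi_2:(M,0)\to(M',0)$ be formal equivalences. Then $\Psi_1=\Psi_2$ in each of the following cases:
\begin{itemize}
\item[(i)] they have the same $2$-jet at $0$ and the same restriction to $S$;
\item[(ii)] they have the same jet of order $\max\{2,\ell\}$ at $0$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $\Psi_1\neq\Psi_2$ and apply Lemma \ref{lem:log} to $\Psi_2^{-1}\circ\Psi_1$. We get an infinitesimal automorphism $X\neq0$ of order $m\geq3$. In case (i) it is divisible by $w$, and in case (ii) we have $m>\ell$.

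\smallskip\noindent
{\it Step 1. If $m>\ell$, then $X$ is divisible by $w$.}

Set $\tau=0$ in the right-hand side of \eqref{eq:tangent}. By \eqref{eq:order},
$$
\bar A(\chi,0)\,Q_\tau(z,\chi,0)+\sum_i\bar B_i(\chi,0)\,R_{\chi_i}(z,\chi)\in(z)^m\,.
$$
At $z=0$ this gives $\bar A(\chi,0)=0$, by \eqref{eq:normal}. It then gives $\sum_i\bar B_i(\chi,0)\,\partial_iR_\alpha=0$ for all $|\alpha|\leq\ell$, so that $\bar B_i(\chi,0)=0$ for all $i$.

\smallskip\noindent
{\it Step 2. A factorization of $f$.}

In both cases we can now write $X=w^jX'$, with $j\geq1$ and $X'$ not divisible by $w$. Let $A',B'_i$ be the coefficients of $X'$, and let $f'$ and $g'$ be the left-hand and right-hand sides of \eqref{eq:tangent} formed with them. Then
$$
f=Q^jf'=\tau^jg'\,.
$$
The prime $\tau$ does not divide $Q$, because $R\neq0$. Hence there is a series $\Phi$ such that
\begin{equation}\label{eq:factor}
f=Q^j\tau^j\Phi\,,\qquad g'=Q\cdot Q^{j-1}\Phi\,.
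\end{equation}
We claim that $Q^{j-1}\Phi\in(z,\tau)$. This is clear if $j\geq2$. If $j=1$, note that the $(z,\tau)$-adic order is additive on products and equals one on both $Q$ and $\tau$. By \eqref{eq:order}, the order of $\Phi$ is then at least $m-2\geq1$.

\smallskip\noindent
{\it Step 3. The contradiction.}

Let $\Lambda(z,\chi)$ be the value of $Q^{j-1}\Phi$ at $\tau=0$, so that $\Lambda(0,\chi)=0$. Put $\eta=\sum_i\bar B_i'(\chi,0)\partial_{\chi_i}$. At $\tau=0$ the second identity in \eqref{eq:factor} reads
$$
\bar A'(\chi,0)\,Q_\tau(z,\chi,0)+\eta R=\Lambda R\,.
$$
Setting $z=0$ gives $\bar A'(\chi,0)=0$. Thus $\eta R=\Lambda R$, and $\eta=0$ by Proposition \ref{prop:rigid}. All the coefficients of $X'$ vanish on $S$, contrary to the choice of $j$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $M,M'\subset\bC^N$ be smooth real hypersurfaces, with $M$ $k$-nondegenerate at $x_0$. Two germs at $x_0$ of smooth CR diffeomorphisms from $M$ to $M'$ coincide if they have the same jet of order $\max\{2,k\}$ at $x_0$. The same holds for formal equivalences and, if $M$ and $M'$ are real-analytic, for local biholomorphisms.
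\end{theorem}

\begin{proof}
Since $\ell\leq k$, the formal and holomorphic statements follow from Theorem \ref{thm:segre}(ii). In the smooth case we conclude that the two maps have the same Taylor series. By Ebenfelt's theorem \cite{Eb}, germs of smooth CR diffeomorphisms of a $k$-nondegenerate hypersurface with the same $2k$-jet are equal.
\end{proof}

\section{Regular hypersurfaces and the contact algebra}\label{sec:4}

\subsection{The core of a regular hypersurface}

\begin{definition}
We call $M$ \emph{regular} at $x_0$ if all the ranks \eqref{eq:ranks} are constant near $x_0$.
\end{definition}

This is the constancy of the ranks of the Freeman bundles \cite{Fr} assumed in \cite{San}; see \cite[Appendix]{KZ}. Throughout this section $M$ is regular and $k$-nondegenerate at $0$, with Levi form of rank $r$. After a linear change of $z$,
$$
Q=\tau+2i\sum_{a=1}^r\varepsilon_az_a\chi_a+O(3)\,,\qquad\varepsilon_a=\pm1\,.
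$$
We write $z=(s,z'')$ and $\chi=(\chi',\chi'')$ with $s,\chi'\in\bC^r$, and put $p_a=Q_{z_a}$ for $a\leq r$. For a polynomial $q(s)$ we set
$$
q^*(p)=\bar q(\varepsilon_1p_1,\ldots,\varepsilon_rp_r)\,.
$$

With $w=Q$, both $(z,w,\chi)$ and $(z,w,p,\chi'')$ are coordinate systems for the ring $\bC[[z,\chi,\tau]]$. The antiholomorphic tangent fields are the derivatives in $\chi$, or equivalently in $(p,\chi'')$, at fixed $(z,w)$. Up to the order and signs of its components, the complex gradient of $w-Q$ is
$$
G=(1,Q_{z_1},\ldots,Q_{z_n})\,.
$$
Regularity therefore implies that the matrix of the derivatives of $G$ of order at most $D$ in $(p,\chi'')$ has constant rank $e_D$. By this we mean that some minor of size $e_D$ is a unit and all larger minors vanish identically.

Since $1,p_1,\ldots,p_r$ are components of $G$ and $e_1=r+1$, the case $D=1$ shows that $G$ does not depend on $\chi''$. In particular $r\geq1$. From now on we restrict $G$ to $z''=0$ and write $G=G(s,w,p)$.

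\begin{lemma}\label{lem:core}
\hfill
\begin{itemize}
\item[(i)] The core $\gh$ consists of polynomials in $s$. It contains $1,s_1,\ldots,s_r$ and is closed under differentiation, hence under translations. Moreover $k+r\leq N$.
\item[(ii)] The $\bC[[s,w]]$-module spanned by the components of $G$ has a basis $G_1,\ldots,G_N$ with $G_i\in(p)^{D_i}$, such that the parts $g_i(p)$ of degree $D_i$ of $G_i(0,0,p)$ form a basis of $\gh^*=\{q^*\mid q\in\gh\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K\subset\bC[[p]]$ be the span of the components of $G(0,0,p)$. Differentiating the last identity in \eqref{eq:normal} with respect to $\chi_j$ at $\chi=0$, $w=0$ gives
$$
\bar h_j(\chi)=-Q_{z_j}(0,\chi,0)\,.
$$
Thus $\bar H$ is obtained from $K$ by the substitution $p_a=2i\varepsilon_a\chi_a+O(|\chi|^2)$. It follows that $\gh\subset\bC[s]$ and $\gr K=\gh^*$. As $1,p_a\in K$, the core contains $1$ and the $s_a$.

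Next let $g\in\gr K$ be the initial form, of degree $D\geq1$, of $v_0\cdot G(0,0,p)$, where $v_0\in\bC^N$. By constancy of rank, $v_0$ extends to a vector $v(p)\in\bC[[p]]^N$ with
$$
v(p)\cdot\partial_p^\alpha G(0,0,p)=0\qquad\text{for all }|\alpha|<D\,.
$$
Differentiate in $p_a$ at $p=0$ and put $v_a=\partial_av(0)$. We obtain that $v_a\cdot G(0,0,p)$ has order at least $D-1$ and that its part of degree $D-1$ is $-\partial_ag$. So $\gr K$ is closed under differentiation, and the same is true of $\gh$. In particular $\gh^D\neq0$ for $0\leq D\leq k$. Since $\dim\gh^1=r$, we get $N\geq k+r$.

For (ii), consider the vectors $v\in\bC[[s,w]]^N$ such that $v\cdot G\in(p)^D$. They form the kernel of a matrix of constant rank. This kernel is a direct summand, and its fibre at $s=w=0$ is the kernel of the matrix at that point. It is zero for $D=k+1$. A basis adapted to this flag of summands gives the required $G_i$.
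\end{proof}

By (i), restriction to $z''=0$ is injective on $H$ and does not change initial forms. We therefore regard $H$ as a subspace of $\bC[[s]]$.

\subsection{The leading term of a symmetry}
The variables $(s,w,p)$ are the standard coordinates on the space of $1$-jets of functions of $s$. Polynomials in them are the generating functions of the complex contact algebra. We give $s$ and $w$ weight $1$, and $p$ weight $0$.

\begin{definition}
Let $F(s,w,p)$ be a homogeneous polynomial of degree $m$ in $(w,p)$ with coefficients in $\bC[[s]]$. We say that $F$ \emph{preserves} a subspace $K\subset\bC[[s]]$ if $F(s,\varphi,\partial\varphi)\in K$ for all $\varphi\in K$.
\end{definition}

\begin{lemma}\label{lem:lowest}
If $F\neq0$ preserves $K$, then its part $F_0$ of lowest weight preserves $\gr K$.
\end{lemma}

\begin{proof}
Polarizing $F$ gives a symmetric $m$-linear map $K^m\to K$. Let $\varphi_1,\ldots,\varphi_m\in K$ have initial forms of degrees $d_1,\ldots,d_m$. A monomial of weight $b$ contributes terms of order at least $b+\sum_i(d_i-1)$ to the value of this map. If $F_0$ has weight $a$, the part of degree $a+\sum_i(d_i-1)$ of the value is therefore the polarization of $F_0$ evaluated on the initial forms. It lies in $\gr K$, and multilinearity completes the proof.
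\end{proof}

\begin{proposition}\label{prop:symbol}
If $M$ has an infinitesimal automorphism of order $m\geq1$, then there exist $0\leq d\leq m$ and a nonzero $q\in\gh^d$ such that $w^{m-d}q^*(p)$ preserves $\gh$.
\end{proposition}

\begin{proof}
We restrict \eqref{eq:tangent} to $z''=0$ and pass to leading terms three times.

\smallskip\noindent
{\it Step 1. A generating function which preserves $H$.}

Identify $y\in\bC^N$ with the part of $Q(s,0,y)$ which is linear in $y$,
$$
\varphi_y(s)=\tau+\sum_j\chi_jh_j(s)\in H\,.
$$
This is an isomorphism $\bC^N\to H$. Let $Y:\bC^N\to\bC^N$ be the initial form of $(\bar B,\bar A)$, a nonzero homogeneous map of degree $m$. The right-hand side of \eqref{eq:tangent} equals $\varphi_{Y(y)}(s)+O(|y|^{m+1})$.

The left-hand side equals $\cF(s,Q,Q_s)$, where
$$
\cF(s,w,p)=\sum_ic_i(s,w)\,G_i(s,w,p)
$$
for some $c_i\in\bC[[s,w]]$. Let $F$ be the part of $\cF$ of lowest degree in $(w,p)$. The map $(s,y)\mapsto(s,\varphi_y,\partial\varphi_y)$ is a submersion at the origin, because $\gh$ contains $1,s_1,\ldots,s_r$. Hence $F(s,\varphi_y,\partial\varphi_y)$ is not identically zero, and it is the part of the left-hand side of lowest degree in $y$. It follows that $F$ has degree $m$ and that
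$$
F(s,\varphi_y,\partial\varphi_y)=\varphi_{Y(y)}\,.
$$
Thus $F$ preserves $H$.

\smallskip\noindent
{\it Step 2. A generating function which preserves $\gh$.}

Let $\tilde g_i(s,p)$ be the part of $G_i(s,0,p)$ of degree $D_i$ in $p$. Since $\tilde g_i(0,p)=g_i(p)$, the $\tilde g_i$ are linearly independent over $\bC[[s]]$. So the lowest terms of the summands $c_iG_i$ cannot cancel, and
$$
F=\sum_{D_i\leq m}\gamma_i(s)\,w^{m-D_i}\,\tilde g_i(s,p)
$$
for some $\gamma_i\in\bC[[s]]$. The $g_i$ are linearly independent, so the part $F_0$ of $F$ of lowest weight is a combination of the $g_i(p)$ with coefficients in $\bC[s,w]$. By Lemma \ref{lem:lowest}, $F_0$ preserves $\gh$.

\smallskip\noindent
{\it Step 3. Removal of the variables $s$.}

Let $j$ be the least exponent of $w$ occurring in $F_0$. Choose $s_0\in\bC^r$ such that the coefficient of $w^j$ in $F_0(s_0,w,p)$ is nonzero. This coefficient lies in $\gh^*$ and has degree $d=m-j$, so it equals $q^*(p)$ for some $q\in\gh^d$.

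Since $\gh$ is invariant under translations, $F_0(s+s_0,w,p)$ also preserves $\gh$. Its part of lowest weight is $w^jq^*(p)$, and a second application of Lemma \ref{lem:lowest} concludes the proof.
\end{proof}

\subsection{Semidefinite Levi forms}

\begin{theorem}\label{thm:definite}
Let $M\subset\bC^N$ be a smooth real hypersurface which is regular and finitely nondegenerate at $x_0$, with semidefinite Levi form at $x_0$. Then germs at $x_0$ of smooth CR diffeomorphisms of $M$ onto any hypersurface, as well as formal equivalences, are determined by their $2$-jets at $x_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:log} and Theorem \ref{thm:main}, it suffices to exclude infinitesimal automorphisms of order $m\geq3$. Replacing $w$ by $-w$ if necessary, we may assume that all $\varepsilon_a=1$. Suppose that such an automorphism exists. Proposition \ref{prop:symbol} gives a nonzero $q\in\gh^d$, $d\leq m$, such that
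$$
\Theta(\varphi)=\varphi^{m-d}\,\bar q(\partial\varphi)\in\gh\qquad\text{for all }\varphi\in\gh\,.
$$
The form of $\Theta$ is unchanged by unitary changes of the coordinates $s$. We may thus assume that the maximum of $|q|$ on the unit sphere is attained at $(1,0,\ldots,0)$. Let $J$ be the ideal $(s_2,\ldots,s_r)$. The first derivatives of $q$ in $s_2,\ldots,s_r$ vanish at this maximum, so
$$
q\equiv c\,s_1^d\pmod{J^2}\,,\qquad c\neq0\,.
$$

Call $\varphi\in\gh^D$ \emph{axial} if $\varphi\equiv b\,s_1^D$ modulo $J^2$ for some $b\neq0$. For such a $\varphi$, with $D\geq1$, we have $\partial_1\varphi\equiv bDs_1^{D-1}$ modulo $J^2$, and $\partial_a\varphi\in J$ for $a\geq2$. Therefore
$$
\Theta(\varphi)\equiv\bar c\,b^mD^d\,s_1^{mD-d}\pmod{J^2}\,.
$$
So $\Theta(\varphi)$ is axial of degree $mD-d$. If $D\geq\max\{1,d\}$, then $mD-d\geq(m-1)D>D$.

There is an axial element of degree $\max\{1,d\}$, namely $q$ if $d\geq1$ and $s_1$ if $d=0$. Its iterates under $\Theta$ are nonzero elements of $\gh$ of unbounded degree. This is impossible, since $\dim\gh=N$.
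\end{proof}

\begin{corollary}\label{cor:generic}
Let $M\subset\bC^N$ be a connected, holomorphically nondegenerate, real-analytic hypersurface. At every point outside a proper real-analytic subvariety, local CR diffeomorphisms of $M$ are determined by their jets of order $\max\{2,N-2\}$. If $M$ is pseudoconvex, they are determined there by their $2$-jets.
\end{corollary}

\begin{proof}
Holomorphic nondegeneracy implies that $e_{N-1}=N$ on a dense open set \cite[Ch.~XI]{BER}. Outside the subvariety on which one of $e_1,\ldots,e_{N-1}$ is not maximal, $M$ is therefore regular and $k$-nondegenerate for some $k$. If the Levi form is semidefinite, in particular if $r=1$, we apply Theorem \ref{thm:definite}. Otherwise $r\geq2$, so $k\leq N-2$ by Lemma \ref{lem:core}, and we apply Theorem \ref{thm:main}.
\end{proof}

\section{Homogeneous models and optimality}\label{sec:5}

The sphere $\Im w=|z|^2$ has the automorphism $(z,w)\mapsto(z,w)/(1-w)$, whose $1$-jet at $0$ is that of the identity. So the order $2$ cannot be lowered in any of our statements. The next two examples deal with higher orders.

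\begin{example}[{\it Arbitrary $k\geq2$ and $N\geq3$}]\label{ex:point}
Consider the hypersurface, of the kind studied in \cite{KM},
$$
\Im w=|z_1|^2+\Re(z_2\bar z_1^k)+|z_3|^2+\cdots+|z_n|^2\,.
$$
Its core at $0$ is spanned by $1,z_1,z_1^k,z_3,\ldots,z_n$, so it is $k$-nondegenerate there. The substitution $z_2\mapsto z_2+iz_1^k$ is an automorphism with the same $(k-1)$-jet as the identity. Hence Theorem \ref{thm:main} is optimal.
\end{example}

\begin{example}[{\it Homogeneous hypersurfaces}]\label{ex:homog}
Regularity alone does not lower the order. In the contact algebra of signature $(1,1)$, let $u$ be a null holomorphic linear coordinate. The negative part, the grading element and the monomials $u^a\bar u^b$, $a,b\leq k$, span a graded subalgebra. The construction of models in \cite{San} then suggests the hypersurface
$$
M_k\subset\bC^{k+2}\,,\qquad\Im w=\Re\sum_{a=1}^k\zeta_a\bar u^a\,,\qquad k\geq2\,,
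$$
whose properties we check directly. Homogeneous examples of this kind go back to Labovskii \cite{Lab}; see also \cite{MM}, and \cite{SZ} for $k=2$.

The core at $0$ is spanned by $1,\zeta_1,u,u^2,\ldots,u^k$, so $M_k$ is $k$-nondegenerate at $0$. Put $\zeta_0=iw$ and $\zeta(t)=\sum_{a=0}^k\zeta_at^a$. The equation becomes $\Re\zeta(\bar u)=0$. It is preserved by the maps
$$
\bigl(u,\zeta(t)\bigr)\mapsto\bigl(u+b,\zeta(t-\bar b)\bigr)\qquad\text{and}\qquad
\zeta_a\mapsto\zeta_a+\sum_{b'=0}^kC_{ab'}u^{b'}\,,
$$
where $b\in\bC$ and $C$ is skew-Hermitian. The first family moves any point to one with $u=0$, and the second moves such a point to the origin. Thus $M_k$ is homogeneous, hence regular and $k$-nondegenerate everywhere.

The automorphism $\zeta_k\mapsto\zeta_k+iu^k$ has the same $(k-1)$-jet at $0$ as the identity. By homogeneity, $k$-jets are needed at every point of $M_k$. Taking $k=N-2$ shows that Corollary \ref{cor:generic} is optimal for $N\geq4$. Adding terms $\pm|z_j|^2$ in new variables gives the same conclusion for every indefinite signature, so semidefiniteness is necessary in Theorem \ref{thm:definite}.
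\end{example}

\begin{remark}
Essential finiteness cannot be dropped from Theorem \ref{thm:segre}(i). For $j\geq3$, the hypersurface
$$
\Im w=|z_1|^2+\bigl(\Im(z_2\bar w^j)\bigr)^2
$$
is of finite Bloom--Graham type at $0$ and is Levi nondegenerate at the nearby points with $z=0$, $w\neq0$. The automorphism $z_2\mapsto z_2+w^j$ fixes the Segre variety $\{w=0\}$ pointwise and has the $2$-jet of the identity.
\end{remark}

\begin{remark}
The hypersurfaces of Theorem \ref{thm:definite} with $k\geq2$ are foliated by complex manifolds. The theorem thus complements the $2$-jet problem for pseudoconvex hypersurfaces with holomorphically nondegenerate multitype model raised in \cite{BKM}. We do not know whether it holds at finitely nondegenerate pseudoconvex points which are not regular. Nor do we address the optimal order in higher codimension.
\end{remark}

\appendix
\section{Proof of Proposition \ref{prop:rigid} in the essentially finite case}\label{app}

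Let $\cO=\bC[[\chi]]$, with maximal ideal $\gm$, and let $I$ be the $\gm$-primary ideal generated by the $R_\alpha$. We replace the order in $\chi$ by a Rees valuation of $I$, which we construct explicitly.

\smallskip\noindent
{\it Step 1. Puiseux expansions.}

By the theorem of Northcott and Rees \cite[Theorem 14.14]{Mat}, there are $n$ complex linear combinations $q_1,\ldots,q_n$ of the $R_\alpha$ which form a system of parameters and satisfy
$$
I^{c+1}=(q_1,\ldots,q_n)\,I^c\qquad\text{for some }c\,.
$$
Then $\cO$ is finite over the power series ring $\bC[[q]]$. A derivation of $\cO$ which kills all the $q_i$ is therefore zero. In particular the Jacobian of $q$ is nonzero, so $\ell$ is finite.

Let $\kappa$ be an algebraic closure of the field of rational functions $\bC(u_2,\ldots,u_n)$, and put $u_1=1$. The substitution $q_i=tu_i$ embeds $\bC[[q]]$ in $\kappa[[t]]$. The field of Puiseux series over $\kappa$ is algebraically closed and $\cO$ is finite over $\bC[[q]]$. So this embedding extends to
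$$
\iota:\cO\longrightarrow\kappa[[t^{1/e}]]
$$
for some integer $e\geq1$, and to the fields of fractions.

Let $\mu$ be the least order in $t$ of an element of $\iota(I)$. Then $(c+1)\mu=1+c\mu$, so $\mu=1$. As $I$ contains a power of $\gm$, the elements of $\iota(\gm)$ have order at least $1/e$.

For a rational number $a$, let $V_a\subset\kappa$ be the complex vector space of the coefficients of $t^a$ in those $\iota(g)$, $g\in\cO$, which have order at least $a$. It is finite-dimensional, because a sufficiently high power of $\gm$ contributes nothing to it.

\smallskip\noindent
{\it Step 2. The leading part of $\eta$.}

Suppose that $\eta\neq0$. The derivations $\partial/\partial u_i$, $i\geq2$, extend uniquely to $\kappa$ and act on Puiseux series coefficientwise. Set
$$
\cD=b_1\,t\partial_t+\sum_{i\geq2}b_i\,\partial_{u_i}\,,\qquad
b_1=\iota\Bigl(\frac{\eta q_1}{q_1}\Bigr)\,,\quad b_i=\iota\Bigl(\eta\,\frac{q_i}{q_1}\Bigr)\,.
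$$
The maps $\cD\circ\iota$ and $\iota\circ\eta$ are derivations along $\iota$ which agree on the $q_i$. By continuity they agree on $\bC[[q]]$, and hence on its algebraic extension $\cO$.

The $b_i$ are not all zero. Let $\epsilon$ be the least of their orders and let $\beta_i\in\kappa$ be the coefficient of $t^\epsilon$ in $b_i$. Define a $\bC$-linear map $T:\kappa\to\kappa$ by
$$
T=\beta_1+\sum_{i\geq2}\beta_i\,\partial_{u_i}\,.
$$
Since $T(1)=\beta_1$ and $T(u_i)=\beta_1u_i+\beta_i$, the map $T$ does not kill all of $u_1,\ldots,u_n$.

\smallskip\noindent
{\it Step 3. The contradiction.}

Apply $\iota$ to the coefficients of $R$, viewed as a series in $z$. We get
$$
\iota(R)=t\,h+o(t)\,,\qquad\iota(\eta R)=t^{1+\epsilon}\,Th+o(t^{1+\epsilon})\,,
$$
with $h\in V_1[[z]]$. The complex span of the coefficients of $h$ contains $u_1,\ldots,u_n$, by the choice of the $q_i$. Hence $Th\neq0$.

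Since $\kappa[[z]]$ is a domain, the identity $\eta R=\Lambda R$ now gives
$$
\iota(\Lambda)=t^\epsilon\lambda+o(t^\epsilon)\,,\qquad\lambda\in V_\epsilon[[z]]\,,\qquad Th=\lambda h\,.
$$
By Lemma \ref{lem:eigen}, $\lambda$ does not depend on $z$. It vanishes at $z=0$ because $\Lambda$ does. So $\lambda=0$, which contradicts $Th\neq0$.\qed

\end{document}
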